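\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bP}{\mathbb{P}}

\begin{document}
\title[Weyl bounds for generic metrics]{Resonances for manifolds hyperbolic
near infinity: Weyl bounds for generic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,g_0)$ be a conformally compact manifold of dimension $n+1$, hyperbolic
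near infinity, and let $K\subset X$ be compact with nonempty interior $U$. We
show that almost every smooth metric $g$ equal to $g_0$ outside $K$ has at
least $(2\kappa\Vol(U,g)-o(1))r^{n+1}$ resolvent resonances in the disc of
radius $r$, where $\kappa$ is Weyl's constant. The coefficient $2\kappa$ is
optimal, and this many resonances lie within nearly logarithmic distance of the
critical line. When $K$ is a ball in hyperbolic space, we obtain the exact
asymptotics of the counting function for almost every metric.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

On a complete manifold of infinite volume, the discrete spectral data of the
Laplacian are its resonances, the poles of the continued resolvent. One would
like to count them as Weyl's law counts eigenvalues. A compact manifold of
dimension $m$ and volume $V$ has about $\kappa Vr^m$ eigenvalues below $r^2$,
where
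\[
\kappa=\frac{(4\pi)^{-m/2}}{\Gamma(\frac m2+1)},
\]
so in the frequency variable its resolvent has about $2\kappa Vr^m$ poles of
modulus at most $r$. For resonances, upper bounds of order $r^m$ are available
in many settings. Matching lower bounds are scarce, especially in odd
dimensions.

In this paper we show that a generic compactly supported perturbation of a
metric hyperbolic near infinity has, to leading order, at least as many
resonances as it would if the perturbed region were a closed cavity. No
assumption is made on the dimension, the topology, or the geodesic flow.

Let us describe the setting. Throughout, $X$ is the interior of a compact
manifold with boundary $\overline X$ of dimension $m=n+1\ge2$. A metric $g$ on
$X$ is \emph{conformally compact} if it becomes a smooth metric on
$\overline X$ after multiplication by the square of a boundary defining
function. Such a metric is \emph{hyperbolic near infinity} if its sectional
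curvatures equal $-1$ outside a compact set. The resolvent
$(\Delta_g-s(n-s))^{-1}$ of the positive Laplacian then continues
meromorphically to $\mathbb C$ \cite{MM,GZ95}. We write $\cR_g$ for its poles,
repeated according to the rank of the residue, and set
\[
N_g(r)=\#\{\zeta\in\cR_g:|\zeta-\tfrac n2|\le r\},\qquad
\widetilde N_g(r)=m\int_1^rN_g(t)\,\frac{dt}t .
\]
By work of Cuevas--Vodev \cite{CV} and Borthwick \cite{B08},
\begin{equation}\label{upper}
N_g(r)=O(r^m).
\end{equation}

There is no universal lower bound, since $\mathbb H^{n+1}$ has no resonances
for even $n$. For surfaces, Guillop\'e and Zworski \cite{GZ97} proved a lower
bound of order $r^2$ when the $0$-volume is nonzero. Borthwick \cite{B08}
extended this to compact perturbations of convex cocompact manifolds, with the
Euler characteristic replacing the $0$-volume in odd dimensions. His bound
counts scattering resonances, which include points determined by the conformal
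infinity. It passes to $N_g$ when these points are known to be few, as in the
examples of Guillarmou--Naud \cite{GN}.

The general case was treated by Borthwick, Christiansen, Hislop and Perry
\cite{BCHP}. Fix $g_0$ hyperbolic near infinity and a compact set $K$ with
interior $U\ne\emptyset$. Let $\cG(g_0,K)$ be the space of smooth metrics equal
to $g_0$ outside $K$, with the $C^\infty$ topology. Their main theorem states
that
\begin{equation}\label{order}
\limsup_{r\to\infty}\frac{\log N_g(r)}{\log r}=m
\end{equation}
on an open dense subset of $\cG(g_0,K)$ if $n$ is odd, and on a dense
$G_\delta$ if $n$ is even. Property \eqref{order} says that
$N_g(r)\ge r^{m-\varepsilon}$ along some sequence of radii. We shall remove the
$\varepsilon$, treat all large radii, find the best constant, and locate the
resonances.

For potentials more is known. The generic order of growth was found by
Christiansen--Hislop \cite{CH}. Generic results with sharp constants, for
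potentials supported in a ball, are given by Dinh--Vu \cite{DV} and Cunningham
\cite{Cun} in Euclidean space and by Borthwick--Crompton \cite{BC} in
hyperbolic space. They start from radial examples that attain an explicit upper
bound. Closest in spirit to our work is Sj\"ostrand's Weyl law \cite{Sj14} for
semiclassical resonances near the real axis, for randomly perturbed potentials
supported in a strictly convex subset of Euclidean space.

To state our results, let $\cA$ be the Fr\'echet space of smooth
$g_0$-symmetric endomorphisms of $TX$ that vanish outside $K$. The map
$A\mapsto g_A=g_0(e^A\,\cdot\,,\cdot)$ is a homeomorphism from $\cA$ onto
$\cG(g_0,K)$. Following the idea of prevalence \cite{HSY}, we say that a set
$\cW$ contains \emph{almost every} metric if there is a compactly supported
probability measure $\bP$ on $\cA$ such that, for every $A_0\in\cA$, we have
$g_{A_0+A}\in\cW$ for $\bP$-almost every $A$. We call $g'$ an \emph{interior
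modification} of $g$ if $g'=g$ outside a compact subset of $U$. Put
\[
V(g',g)=\Vol(K,g')-\Vol(K,g)
\]
and, for a positive function $\gamma$,
\[
N_g^\gamma(r)=\#\{\zeta\in\cR_g:|\zeta-\tfrac n2|<r,\
\Re\zeta>\tfrac n2-\gamma(r)\}\le N_g(r).
\]

\begin{theorem}\label{thm:main}
Let $(X,g_0)$ be hyperbolic near infinity, let $K\subset X$ be compact with
interior $U\neq\emptyset$, and suppose that $\gamma(r)/\log r\to\infty$. There
is a dense set $\cW\subset\cG(g_0,K)$, containing almost every metric, for
which the following hold.

\noindent(i) Every $g\in\cW$ satisfies
\begin{equation}\label{weyl}
\liminf_{r\to\infty}\frac{N^\gamma_g(r)}{r^{n+1}}\ge2\kappa\Vol(U,g).
\end{equation}
(ii) If $g'$ is an interior modification of $g\in\cW$, then $g'\in\cW$, and for
every $f\in C_0^\infty(\mathbb C)$,
\begin{multline}\label{relweyl}
\lim_{r\to\infty}\frac1{r^{m}}\Bigl[\sum_{\zeta\in\cR_{g'}}
f\Bigl(\frac{\zeta-n/2}r\Bigr)-\sum_{\zeta\in\cR_{g}}
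f\Bigl(\frac{\zeta-n/2}r\Bigr)\Bigr]\\
=m\kappa V(g',g)\int_{\mathbb R}f(iy)|y|^n\,dy .
\end{multline}
(iii) With $\limsup$ in place of $\liminf$, \eqref{weyl} holds on a dense
$G_\delta$ subset of $\cG(g_0,K)$ containing $\cW$.
\end{theorem}

By a \emph{smooth domain} we mean the interior of a compact $m$-dimensional
submanifold with boundary of $X$. When $U$ is one, the metrics in $\cW$ have
the largest number of resonances that their volume allows.

\begin{theorem}\label{thm:max}
Suppose in addition that $K$ is the closure of a smooth domain. There is a
function $0\le N_{\rm ext}(r)=O(r^m)$, depending only on $(g_0,K)$, such that
\begin{equation}\label{max}
\widetilde N_g(r)\le2\kappa\Vol(K,g)\,r^m+N_{\rm ext}(r)+o(r^m)
\end{equation}
for every $g\in\cG(g_0,K)$, with equality for every $g\in\cW$. Moreover,
\eqref{relweyl} holds for any two metrics $g,g'\in\cW$.
\end{theorem}

For a closed ball $K$ of radius $r_0$ in $\mathbb H^{n+1}$, Borthwick
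\cite[Theorem 1.1]{B10} proved that every $g\in\cG(g_0,K)$ satisfies
\begin{equation}\label{ballupper}
\widetilde N_g(r)\le(B_g+o(1))r^m,\qquad
B_g=B^{(0)}+2\kappa V(g,g_0)+B^{(2)}(r_0).
\end{equation}
Here $B^{(0)}$ is $2/m!$ for odd $n$ and $0$ for even $n$, and
\begin{equation}\label{B2}
B^{(2)}(r_0)=\frac m{\pi\Gamma(n)}\int_{-\pi/2}^{\pi/2}\int_0^\infty
\frac{[H(xe^{i\theta},r_0)]_+}{x^{n+2}}\,dx\,d\theta
\end{equation}
for an elementary function $H$, continuous in $r_0$, given in
\cite[\S1]{B10}. He showed that the corresponding constant is attained by a
spherical obstacle. It is also attained by almost every metric.

\begin{corollary}\label{cor:ball}
If $K$ is a closed ball in $(X,g_0)=\mathbb H^{n+1}$, then
$N_g(r)\sim B_g\,r^{n+1}$ for every $g\in\cW$.
\end{corollary}

\begin{remark}
The coefficient $2\kappa$ in \eqref{weyl} cannot be increased for any
$(g_0,K)$. To see this, apply \eqref{max} on a smooth domain containing $K$ to
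metrics of large volume.
\end{remark}

\begin{remark}
By (ii), membership in $\cW$ depends only on the germ of $g$ along
$\partial U$. Any metric can thus be moved into $\cW$ by an arbitrarily small
change in an arbitrarily thin layer, and \eqref{weyl} then survives every
interior modification, however large.
\end{remark}

\begin{remark}
We do not prove that \eqref{weyl} itself holds on a residual set, and we do not
classify the exceptional metrics. In particular, the openness assertion of
\cite{BCHP} for odd $n$ is not contained in Theorem \ref{thm:main}. We also do
not know whether $r^{-m}N_{\rm ext}(r)$ converges in general.
\end{remark}

For even $n$, the proof in \cite{BCHP} constructs one metric with many
resonances and spreads its order of growth by plurisubharmonicity. Our proof of
Theorem \ref{thm:main} needs no example. We show that, for a random metric, the
continued resolvent restricted to $U$ is almost polynomially bounded at most
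points of the nonphysical half-plane. This forces the relative scattering
determinant of any interior modification to tend to $1$ away from the critical
line. The two resonance counts then differ only by the scattering phase. We may
remove nearly all the volume of $U$ by an interior modification, and the
modified metric still has a nonnegative number of resonances. This gives
\eqref{weyl}.

The principle that small random perturbations tame a non-self-adjoint resolvent
and produce Weyl laws comes from the work of Hager, Sj\"ostrand and Bordeaux
Montrieux \cite{HS,Sj09,BMS}. As in \cite{Sj09}, the symmetry of the operator is
what makes local perturbations sufficient. Our way of obtaining the bound is to
differentiate the logarithm of the scattering determinant twice with respect to
the metric.

The paper is organized as follows. Section \ref{sec:det} expresses the relative
scattering determinant as a determinant on a compact region and relates its size
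to resonance counts. The random resolvent bound is proved in section
\ref{sec:random}, and Theorem \ref{thm:main} in section \ref{sec:lower}. Section
\ref{sec:asymp} contains the proofs of Theorem \ref{thm:max} and Corollary
\ref{cor:ball}. Three elliptic estimates are collected in Appendix
\ref{app}.

\section{The relative scattering determinant}\label{sec:det}

From now on we use the variable $z=s-n/2$ and write
\[
R_g(z)=(\Delta_g-n^2/4+z^2)^{-1},\qquad T_g(z)=R_g(-z)-R_g(z).
\]
The poles of $R_g(z)$ in $\Re z\ge0$ are finite in number and lie in $[0,n/2]$.
Let $E_g(z)$ be the Poisson operator, whose kernel is the boundary value of the
resolvent kernel in one variable, and let $S_g(z)$ be the scattering operator.
Off the diagonal, the kernel of $S_g(z)$ is $2z$ times the boundary value of the
resolvent kernel in both variables. We use the standard identities
\begin{equation}\label{ids}
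E_g(z)S_g(z)^{-1}=-E_g(-z),\qquad T_g(z)=2z\,E_g(-z)E_g(z)^t;
\end{equation}
see \cite{Gui} and \cite[\S3]{B08}. The kernel $T_g(z;x,y)$, taken with respect
to $dg$, is smooth and symmetric, and in each variable it solves
\begin{equation}\label{eq}
\Delta_gu=(n^2/4-z^2)u .
\end{equation}

Given a smooth domain $\Omega$, we regard $R_g(\pm z)$ and $T_g(z)$ as operators
$L^2(\Omega)\to H^2(\Omega)$, by extending by zero and then restricting. We
write $\|\cdot\|_\Omega$ for the operator norm and $\mu_j(\,\cdot\,;\Omega)$ for
the singular values. The spectral theorem and elliptic regularity give
\begin{equation}\label{phys}
\|R_g(z)\|_\Omega\le C|z|,\qquad\Re z\ge n,
\end{equation}
uniformly for $g$ in compact subsets of $\cG(g_0,K)$.

For metrics that agree outside a compact set, let
$\sigma_{g',g}(z)=\det[S_{g'}(z)S_g(z)^{-1}]$. Then
$\sigma_{g'',g}=\sigma_{g'',g'}\sigma_{g',g}$. We need three facts from
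\cite[Propositions 3.1, 3.2 and Corollary 3.6]{B10}; see also
\cite[\S2]{BCHP}. First,
\begin{equation}\label{factor}
\sigma_{g',g}(z)=e^{q(z)}\frac{H_{g'}(-z)}{H_{g'}(z)}\frac{H_g(z)}{H_g(-z)},
\end{equation}
where $H_g$ is the Hadamard product of genus $m$ over $\cR_g-n/2$ and $q$ is a
polynomial of degree at most $m$. Second, $|\sigma_{g',g}|=1$ on the imaginary
axis, and a continuous branch of the phase satisfies
\begin{equation}\label{phase}
\varphi(y):=\frac i{2\pi}\log\sigma_{g',g}(iy)=\kappa V(g',g)\,y|y|^n+O(|y|^n),
\qquad y\to\pm\infty.
\end{equation}
Third, combining \eqref{phase} with the relative counting formula,
\begin{equation}\label{count}
\widetilde N_{g'}(r)-\widetilde N_g(r)=2\kappa V(g',g)r^m+\frac m{2\pi}
\int_{-\pi/2}^{\pi/2}\log|\sigma_{g',g}(re^{i\theta})|\,d\theta+o(r^m).
\end{equation}
In \cite{B10} these facts and \eqref{upper} are also proved when $\Delta_{g'}$
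is replaced by the Dirichlet Laplacian outside a smooth obstacle.

\subsection{A local formula}

\begin{lemma}\label{lem:local}
Suppose that $g'=g$ outside a smooth domain $\Omega$. Define operators
$H^2(\Omega)\to L^2(\Omega)$ by
\[
W=\Delta_{g'}-\Delta_g,\qquad Q=W-WR_{g'}(z)W=(I+WR_g(z))^{-1}W .
\]
Then, as meromorphic functions of $z$,
\begin{align}
\sigma_{g',g}(z)&=\det\nolimits_{L^2(\Omega)}(I+QT_g(z)),\label{det}\\
T_{g'}(z)&=(I-R_{g'}(z)W)\,T_g(z)\,(I+QT_g(z))^{-1}(I-WR_{g'}(z)).\label{TT}
\end{align}
\end{lemma}

\begin{proof}
The resolvent identity shows that $I-WR_{g'}$ is the inverse of $I+WR_g$, that
$I-R_{g'}W$ is the inverse of $I+R_gW$, and that
\[
R_{g'}(z)=R_g(z)-R_g(z)QR_g(z).
\]
Taking boundary values gives $S_{g'}(z)=S_g(z)-2zE_g(z)^tQE_g(z)$. By
\eqref{ids},
\[
S_{g'}(z)S_g(z)^{-1}=I+2zE_g(z)^tQE_g(-z).
\]
The Poisson kernels are smooth on $\overline\Omega\times\partial\overline X$, so
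we may permute the factors cyclically in the determinant. This proves
\eqref{det}. The resolvent identity also gives
\[
(I+R_g(z)W)\,T_{g'}(z)\,(I+WR_g(-z))=T_g(z).
\]
Since $I+WR_g(-z)=(I+WR_g(z))(I+QT_g(z))$, this is \eqref{TT}.
\end{proof}

By \eqref{phys}, $Q$ and the two outer factors in \eqref{TT} have norm $O(|z|)$
for $\Re z\ge n$.

\subsection{An a priori bound}

Call a subset of $\mathbb C$ \emph{negligible} if it can be covered by discs
whose radii have a finite sum. By \eqref{upper}, the set where
$\dist(n/2-z,\cR_g)<3|z|^{-m-1}$ is negligible.

\begin{lemma}\label{lem:apriori}
Let $g$ be hyperbolic near infinity and let $\Omega$ be a smooth domain. If
$\Re z\ge n$, $\dist(n/2-z,\cR_g)\ge|z|^{-m-1}$, and $|z|$ is sufficiently large
depending on $g$ and $\Omega$, then
\[
\sup_{\Omega\times\Omega}|T_g(z;x,y)|\le\exp(|z|^{m+3}).
\]
\end{lemma}

\begin{proof}
Take $\Omega'\Supset\Omega$ and consider
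$E_g:L^2(\partial\overline X)\to L^2(\Omega')$. In \cite[\S3]{B08} the transpose
of the Poisson operator is written as $F(s)(I-K_N(s))^{-1}$, using the
parametrix of \cite{GZ95}. (The choice of cutoffs is corrected in
\cite[\S2]{B10}.) Lemmas 4.2 and 4.4 of \cite{B08} bound the two factors. They
provide radii $r_N\asymp N$, for all large integers $N$, such that
\[
\|E_g(s-n/2)\|\le\exp(N^{m+2})\quad\text{for }|s|=r_N .
\]
The order of the pole at a resonance $\zeta\ne n/2$ is at most its multiplicity,
and the order at $n/2$ is at most two. Multiply by the polynomial
$(s-n/2)^2\prod_{|\zeta|\le r_N}(s-\zeta)$, which has degree $O(N^m)$, and apply
the maximum principle with $N\asymp|z|$ and $r_N>|z|+n$. At the points in
question this gives $\|E_g(\pm z)\|\le\exp(C|z|^{m+2})$. The lemma follows from
\eqref{ids} and interior estimates for \eqref{eq}.
\end{proof}

\subsection{From the determinant to the counting function}

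\begin{lemma}\label{lem:count}
Suppose that, for each $\delta>0$, $\log^+|\sigma_{g',g}(z)|=o(|z|^m)$ as
$z\to\infty$ in the sector $\Re z\ge\delta|z|$ outside a negligible set. Then
\begin{equation}\label{onesided}
\widetilde N_{g'}(r)-\widetilde N_g(r)\le2\kappa V(g',g)r^m+o(r^m).
\end{equation}
If $1/\sigma_{g',g}$ satisfies the same hypothesis, then \eqref{relweyl} holds.
\end{lemma}

\begin{proof}
Let $u_r(z)=r^{-m}\log|\sigma_{g',g}(rz)|$ on a half-disc
$D=\{|z|<R,\ \Re z>0\}$. We first show that $u_r$ is bounded in $L^2(D)$. By
\eqref{upper}, the zeros $w$ of $H_g$ with $|w|>2Rr$ contribute $O(r^m)$ to
$\log|H_g(rz)|$. Each remaining zero $w\neq0$ contributes
\[
\log|z-w/r|+\log(r/|w|)+\Re\sum_{k=1}^m\frac{(rz/w)^k}k .
\]
Apart from the terms with $k=m$, the sum of these expressions is $O(r^m)$ in
$L^2(|z|<R)$, again by \eqref{upper}. Thus \eqref{factor} gives
$u_r=\Re(c_rz^m)+v_r$ with $c_r\in\mathbb C$ and $v_r$ bounded in $L^2(D)$. If
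$|c_r|\to\infty$ along a sequence, a subsequence of $u_r/|c_r|$ converges in
$L^2(D)$ to $\Re(cz^m)$ with $|c|=1$. This function is positive on an open
subset of $D$, because $m\ge2$. But $u_r^+\to0$ in measure by hypothesis. So
$c_r$ is bounded.

It follows that $u_r^+\to0$ in $L^1(D)$. Average \eqref{count} over radii in
$[r,(1+\varepsilon)r]$. The counting functions and the volume term vary by
$O(\varepsilon r^m)$ on this interval, so letting $\varepsilon\to0$ gives
\eqref{onesided}.

Under the second hypothesis, $u_r\to0$ in $L^1(D)$ for every $R$. Green's
formula in the right half-plane gives
\[
r^{-m}\sum_{\Re w>0}\operatorname{ord}_w(\sigma_{g',g})f(w/r)
=\frac1{2\pi}\int_{\Re z>0}u_r\,(\partial_x^2+\partial_y^2)f
+r^{-m}\int_{\mathbb R}f(iy/r)\,d\varphi(y).
\]
The first term on the right tends to zero. By \eqref{phase} and an integration
by parts, the second tends to the right side of \eqref{relweyl}. Up to finitely
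many points, the divisor on the left is $n/2-\cR_{g'}$ minus $n/2-\cR_g$.
Replacing $f(z)$ by $f(-z)$ proves \eqref{relweyl}.
\end{proof}

\section{A resolvent bound for random metrics}\label{sec:random}

Decreasing $\gamma$ strengthens Theorem \ref{thm:main}, and only large $r$
matter. We may therefore assume that
\[
\gamma(r)=\beta(r)\log r,\qquad\beta(r)\nearrow\infty,\qquad
\beta(r^2)\le2\beta(r).
\]
For instance, take $\beta$ constant on the intervals $[2^{2^k},2^{2^{k+1}})$ and
let it at most double from one to the next. Then $\gamma(r)=O(\log^2r)$ and
$\gamma(2r)\le C\gamma(r)$. We abbreviate $\gamma(|z|)$ to $\gamma$. Any fixed
power of $|z|$ is $e^{o(\gamma)}$.

Fix a countable family $\cF$ of smooth domains in $U$ such that every compact
subset of $U$ lies in one of them. If $U$ is a smooth domain we take
$\cF=\{U\}$; otherwise we take an increasing exhaustion of $U$. Let
\[
\Sigma=\{z:|z|\ge2,\ \Re z\ge\gamma(|z|)/2\}.
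\]
We define $\cW=\cW(g_0,K)$ to be the set of $g\in\cG(g_0,K)$ for which there is
a negligible set $Z$ such that, for each $\Omega\in\cF$,
\begin{equation}\label{good}
\log^+\|T_g(z)\|_\Omega=o(\gamma)\quad\text{as }z\to\infty\text{ in }
\Sigma\setminus Z .
\end{equation}
In this section we prove:

\begin{theorem}\label{thm:ae}
The set $\cW$ contains almost every metric and is dense in $\cG(g_0,K)$.
\end{theorem}

\subsection{The measure}

Choose finitely many smooth, trace-free, $g_0$-symmetric endomorphisms $Y_l$ of
$TX$ that span the space of such endomorphisms at each point of $K$. Fix
$\phi\in C_0^\infty(-1,1)$ with $\phi\ge0$ and $\phi=1$ near $0$. For each
$j\ge j_0$, with $j_0$ large, choose a maximal $2^{-j}$-separated set of points
$p$ in $\{\dist(\cdot,X\setminus U)\ge2^{1-j}\}$. Distances here refer to
$g_0$. Let $I_j$ be the set of triples $\alpha=(j,p,l)$, so that
$\#I_j=O(2^{jm})$, and put
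\[
\phi_\alpha=\phi(2^j\dist(\cdot,p)),\qquad\Phi_\alpha=\phi_\alpha Y_l,\qquad
a_j=\exp\bigl(-j\sqrt{\beta(2^j)}\bigr).
\]
The amplitudes satisfy $a_j=O(2^{-Nj})$ for every $N$. On the other hand, for
each fixed $C$,
\begin{equation}\label{amp}
a_j^{-1}=e^{o(\gamma)}\quad\text{if }2^j\le|z|^C .
\end{equation}
Let the $\xi_\alpha$ be independent and uniform on $[-1,1]$, and let $\bP$ be
the law of
\[
A_\xi=\sum_ja_j\sum_{\alpha\in I_j}\xi_\alpha\Phi_\alpha .
\]
The series converges in $\cA$ uniformly in $\xi$. Hence $\bP$ has compact
support, and its support contains $0$.

Fix $A_0\in\cA$ and write $g_\xi=g_{A_0+A_\xi}$. These metrics form a compact
family. They share one volume form, since $A_\xi$ is trace-free. If
$\operatorname{div}$ is the divergence for that form and $\nabla$ is the
gradient of $g_0$, then
\begin{equation}\label{divform}
\Delta_{g_\xi}=-\operatorname{div}\,e^{-A_0-A_\xi}\,\nabla .
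\end{equation}

\subsection{The estimate at a fixed point}

Fix $\Omega\in\cF$, a smooth domain $\Omega'\Supset\Omega$, and
$\varepsilon>0$. For $\Re z\ge n$ put $\Lambda=|z|^{m+3}$. Let $\cB(z)$ be the
set of $\xi$ for which $n/2-z\notin\cR_{g_\xi}$ and
\[
\sup_{\Omega'\times\Omega'}|T_{g_\xi}(z)|\le e^\Lambda,\qquad
\sup_{\Omega\times\Omega}|T_{g_\xi}(z)|\ge e^{\varepsilon\gamma}.
\]
By Lemma \ref{lem:local} and elliptic regularity, the condition
$n/2-z\notin\cR_{g_\xi}$ is open in $(\xi,z)$, and the kernel is continuous
where it holds. So the sets considered below are measurable.

\begin{proposition}\label{prop:prob}
For $\Re z\ge n$ and $|z|$ sufficiently large, $\cB(z)$ has probability at most
$e^{-\varepsilon\gamma/4}$.
\end{proposition}

\begin{proof}
Constants are independent of $\xi$ and $z$. We show that at every point of
$\cB(z)$ some second derivative of $\log\sigma$ is large, and then that this is
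rare.

\emph{Step 1.} Let $\xi\in\cB(z)$. Write $T=T_{g_\xi}(z)$,
$M=\sup_{\Omega\times\Omega}|T|$, and $B=d_xd_yT$. Lemma \ref{lem:markov} gives
\begin{equation}\label{Ck}
\|T\|_{C^k(\overline\Omega\times\overline\Omega)}\le\Lambda^{C_k}M .
\end{equation}
Since $\Delta_x\Delta_yT=(n^2/4-z^2)^2T$, interpolation on $\Omega\times\Omega$
gives
\[
M\le C\|B\|_{C^2}\le C\|B\|_{C^0}^{1/3}\|B\|_{C^3}^{2/3}.
\]
Hence there are $x_0,y_0\in\overline\Omega$ with
\begin{equation}\label{Blarge}
|B(x_0,y_0)|\ge\Lambda^{-C}M .
\end{equation}

Put $A=A_0+A_\xi$, and let $G_l=\partial_t|_{t=0}\,(g_{A+tY_l})^{-1}$ be the
variation of the dual metric. The exponential map is a diffeomorphism from the
trace-free symmetric matrices onto the positive matrices of determinant one.
So at each point of $K$ the $G_l$ span the symmetric tensors that are
trace-free for $g_\xi$. We claim that for all $x,y\in K$ and all complex
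$b\in T_x^*X\otimes T_y^*X$,
\begin{equation}\label{algebra}
\max_{l,l'}\bigl|G_l^{ik}(x)\,G_{l'}^{i'k'}(y)\,b_{ii'}b_{kk'}\bigr|\ge c|b|^2 .
\end{equation}
By homogeneity and compactness, it suffices to show that the left side vanishes
only for $b=0$. If $\eta,\eta'$ are complex null vectors at $x,y$, then
$\eta\otimes\eta$ and $\eta'\otimes\eta'$ are trace-free, so vanishing of the
left side implies $b(\eta,\eta')^2=0$. Null vectors span $\mathbb C^m$ for
$m\ge2$, and the claim follows.

Choose $j$ with $\Lambda^L\le2^j<2\Lambda^L$, where $L$ is a large constant. For
$\alpha=(j,p,l)$, let $W_\alpha=\partial_t|_{t=0}\,\Delta_{g_{A+t\Phi_\alpha}}$.
This is the divergence form operator with coefficient $\phi_\alpha G_l$. If
$\phi_\alpha$ and $\phi_{\alpha'}$ are supported in $\Omega$, the symmetry of
$T$ and integration by parts give
\[
\tr(W_\alpha TW_{\alpha'}T)=\iint\phi_\alpha(x)\phi_{\alpha'}(y)\,
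G_l^{ik}(x)G_{l'}^{i'k'}(y)\,B_{ii'}B_{kk'}\,dg_\xi(x)\,dg_\xi(y).
\]
As $\partial\Omega$ is smooth, we can choose $p,p'$ within $C2^{-j}$ of
$x_0,y_0$ so that both supports lie in $\Omega$. Choose $l,l'$ by
\eqref{algebra} with $b=B(x_0,y_0)$. The contraction of $G_l$, $G_{l'}$ and
$B\otimes B$ has modulus at least $\Lambda^{-C}M^2$ at $(x_0,y_0)$, by
\eqref{Blarge}. On the support of the integrand it differs from that value by at
most $2^{-j}\Lambda^CM^2$, by \eqref{Ck}. These constants do not depend on $L$.
Fixing $L$ large, we obtain
\[
|\tr(W_\alpha TW_{\alpha'}T)|\ge2^{-2jm}\Lambda^{-C}M^2 .
\]

Let $\mathcal V$ consist of the coordinate vectors $e_\alpha$, $\alpha\in I_j$,
and the sums of two distinct ones. Then $\#\mathcal V=e^{o(\gamma)}$. Define
$W_v$ and $\Phi_v$ by linearity. By polarization, some $v\in\mathcal V$ with
$\Phi_v$ supported in $\Omega$ satisfies
\begin{equation}\label{quad}
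|\tr(W_vTW_vT)|\ge e^{-o(\gamma)}M^2 .
\end{equation}
From now on we keep in $\mathcal V$ only those $v$ for which $\Phi_v$ is
supported in $\Omega$.

\emph{Step 2.} For $\xi\in\cB(z)$ and $v\in\mathcal V$, set
\[
D_v(\xi)=\partial_t^2\big|_{t=0}\log\sigma_{g_{\xi+tv},g_\xi}(z).
\]
Write $\Delta_{g_{A+t\Phi_v}}-\Delta_{g_A}=tW_v+t^2W_v'+O(t^3)$. Both $W_v$ and
$W_v'$ have norm $O(2^j)$ from $H^2(\Omega)$ to $L^2(\Omega)$. Expanding
\eqref{det} to second order gives
\[
a_j^{-2}D_v(\xi)=2\tr\bigl[(W_v'-W_vR_{g_\xi}(z)W_v)T\bigr]-\tr(W_vTW_vT).
\]
By \eqref{Ck}, the trace norm of $T:L^2(\Omega)\to H^2(\Omega)$ is at most
$\Lambda^CM$. So the first term on the right is at most $e^{o(\gamma)}M$. Since
$M\ge e^{\varepsilon\gamma}$, \eqref{amp} and \eqref{quad} show that for large
$|z|$
\begin{equation}\label{Dlarge}
\max_{v\in\mathcal V}|D_v(\xi)|\ge e^{\varepsilon\gamma}
\quad\text{for all }\xi\in\cB(z).
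\end{equation}

\emph{Step 3.} Fix $v\in\mathcal V$ and a line in direction $v$ that meets
$\cB(z)$, say at $\xi^0$. The point $\xi^0+tv$ belongs to the parameter cube
only if $|t|\le2$. By \eqref{divform},
$W(t)=\Delta_{g_{\xi^0+tv}}-\Delta_{g_{\xi^0}}$ extends to an entire function of
$t$, and $\|W(t)\|\le Ca_j2^j\le|z|^{-2}$ for $|t|\le8$. By \eqref{phys},
\[
F(t)=\det\bigl(I+(I+W(t)R_{g_{\xi^0}}(z))^{-1}W(t)T_{g_{\xi^0}}(z)\bigr)
\]
is holomorphic for $|t|\le8$. We have $F(0)=1$, and Lemma \ref{lem:width} gives
$\log|F|\le C\Lambda^{m+1}$. By \eqref{det} and the multiplicativity of
$\sigma$,
\[
D_v(\xi^0+tv)=(F'/F)'(t)\quad\text{whenever }\xi^0+tv\in\cB(z).
\]

Jensen's formula shows that $F$ has $O(\Lambda^{m+1})$ zeros $t_i$ in $|t|\le4$.
The Borel--Carath\'eodory inequality shows that $F'/F-\sum_i(t-t_i)^{-1}$ is
$O(\Lambda^{m+1})$ in $|t|\le3$. Thus, for $0<\delta<1$,
\[
|(F'/F)'(t)|\le C\Lambda^{m+1}\delta^{-2}
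\]
on $[-2,2]$ outside a set of length $C\Lambda^{m+1}\delta$. Take
$\delta=e^{-\varepsilon\gamma/3}$. Then the set
$\{\xi\in\cB(z):|D_v(\xi)|\ge e^{\varepsilon\gamma}\}$ meets every line in
direction $v$ in length at most $e^{o(\gamma)-\varepsilon\gamma/3}$. By Fubini's
theorem its probability obeys a bound of the same form. Summing over
$\mathcal V$ and using \eqref{Dlarge} completes the proof.
\end{proof}

\subsection{The almost sure estimate}

\begin{proof}[Proof of Theorem \ref{thm:ae}]
For $\Omega$ and $\varepsilon$ as above, let $Z_\xi$ be the set of $z$ with
$\Re z\ge n$, $|z|\ge2$ and $\xi\in\cB(z)$. The bound in Proposition
\ref{prop:prob} decays faster than any power of $|z|$. By Fubini's theorem,
almost surely
\begin{equation}\label{area}
\int_{Z_\xi}|z|^N\,d^2z<\infty
\end{equation}
for all $N$, all $\Omega\in\cF$, and all rational $\varepsilon>0$. Fix such a
$\xi$ and write $g=g_\xi$.

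Let $z_0\in\Sigma$ be large, with $\dist(n/2-z_0,\cR_g)\ge3|z_0|^{-m-1}$. Let
$D$ be the disc of radius $|z_0|^{-m-1}$ about $z_0$. On $D$ the kernel $T_g$ is
holomorphic, and Lemma \ref{lem:apriori} applies on $\Omega'$. For
$x,y\in\Omega$, the subharmonic function $\log|T_g(z;x,y)|$ is therefore at most
$|z|^{m+3}$ on $D$, and at most $\varepsilon\gamma(|z|)$ on $D\setminus Z_\xi$.
By \eqref{area}, the proportion of $D$ occupied by $Z_\xi$ is $O(|z_0|^{-N})$
for every $N$. The sub-mean value inequality gives
\[
\log|T_g(z_0;x,y)|\le C\varepsilon\gamma(|z_0|)+o(1),
\]
uniformly in $x,y\in\Omega$, with $C$ independent of $\varepsilon$. Lemma
\ref{lem:markov} converts this into a bound for $\|T_g(z_0)\|_\Omega$, at the
cost of a power of $|z_0|$. Since $\varepsilon$ is arbitrary, \eqref{good}
holds.

Finally, $A_0$ was arbitrary and every neighborhood of $0$ in $\cA$ has positive
probability. Hence $\cW$ is dense.
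\end{proof}

\section{Generic lower bounds}\label{sec:lower}

\subsection{Interior modifications}

\begin{proposition}\label{prop:screen}
Let $g\in\cW$, with negligible set $Z$, and let $g'$ be an interior modification
of $g$. Then $\sigma_{g',g}(z)\to1$ as $z\to\infty$ in $\Sigma\setminus Z$, and
$g'\in\cW$.
\end{proposition}

\begin{proof}
Let $\Omega\in\cF$ contain the support of $g'-g$, and choose a smooth domain
$\Omega_0\Subset\Omega$ that also contains it. The operator $Q$ of Lemma
\ref{lem:local} factors through restriction to $\Omega_0$, and the range of
$T_g(z)$ consists of solutions of \eqref{eq}. By Lemma \ref{lem:decay} and
\eqref{good}, the trace norm of $QT_g(z)$ on $L^2(\Omega)$ is at most
\[
|z|^Ce^{-c\Re z}\,\|T_g(z)\|_\Omega\le e^{o(\gamma)-c\gamma/2}
\]
for large $z\in\Sigma\setminus Z$. This tends to zero, so \eqref{det} gives the
first assertion. Now \eqref{TT} gives
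$\|T_{g'}(z)\|_\Omega\le C|z|^2\|T_g(z)\|_\Omega$. Thus \eqref{good} holds for
$g'$ on all sufficiently large members of $\cF$, and hence on all of them.
\end{proof}

\begin{proof}[Proof of part (ii) of Theorem \ref{thm:main}]
Each sector $\Re z\ge\delta|z|$ lies in $\Sigma$ outside a bounded set. Apply
Proposition \ref{prop:screen} and Lemma \ref{lem:count}.
\end{proof}

\subsection{Resonances near the critical line}

\begin{proof}[Proof of part (i) of Theorem \ref{thm:main}]
Let $g\in\cW$ and let $g'$ be an interior modification with $V(g,g')>0$. For
large $r$, choose $x\in(\gamma(r)/2,\gamma(r))$ so that the line $\Re z=x$
misses $Z$. For all $\rho\in(r/2,r)$ outside a set of bounded length, the circle
$|z|=\rho$ also misses $Z$. For such $\rho$, the boundary of
\[
\{z:|z|<\rho,\ \Re z>x\}
\]
lies in $\Sigma\setminus Z$, at distance at least $\gamma(r)/2$ from the origin.
By Proposition \ref{prop:screen}, $|\sigma_{g',g}-1|<1$ there. The argument
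principle and \eqref{factor} show that $n/2-\cR_g$ and $n/2-\cR_{g'}$ have
equally many points in the closure of this region. Discarding the remaining
resonances of $g'$, we get
\begin{equation}\label{thin}
N_g^\gamma(r)\ge N_g(\rho)-N_{g'}(\rho).
\end{equation}

Let $0<\varepsilon<1/2$, and let $\psi$ be smooth and nonincreasing, equal to
$1$ on $[0,1-\varepsilon]$ and to $0$ on $[1,\infty)$. Integrate \eqref{thin},
with $\rho=tr$, against $-\psi'(t)\,dt$. By \eqref{upper}, the excluded radii
contribute $O(r^{m-1})$. The right side becomes the difference of the sums of
$\psi(|\zeta-n/2|/r)$ over $\cR_g$ and $\cR_{g'}$. So \eqref{relweyl} yields
\[
\liminf_{r\to\infty}r^{-m}N_g^\gamma(r)\ge2\kappa(1-\varepsilon)^mV(g,g').
\]
Taking $g'=e^{-h}g$ with $0\le h\in C_0^\infty(U)$, we can make $V(g,g')$
arbitrarily close to $\Vol(U,g)$. This proves \eqref{weyl}. The genericity and
density of $\cW$ are Theorem \ref{thm:ae}.
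\end{proof}

\subsection{The $G_\delta$ statement}

\begin{proof}[Proof of part (iii) of Theorem \ref{thm:main}]
Let $\mathcal U_k$ be the set of $g\in\cG(g_0,K)$ which, for some $r>k$, have
more than $(2\kappa\Vol(U,g)-1/k)r^m$ resonances in the open set
\[
\{\zeta:n<|\zeta-\tfrac n2|<r,\ \tfrac n2-\gamma(r)<\Re\zeta<\tfrac n2\}.
\]
By (i), $\mathcal U_k\supset\cW$. If $g_i\to g$, then \eqref{det} shows that
$\sigma_{g_i,g}\to1$ locally uniformly on
$\{\Re z>0,\ |z|>n\}\setminus(n/2-\cR_g)$. By the argument principle, each
resonance of $g$ in the displayed set persists, with its multiplicity, under
small perturbations. The volume is continuous in $g$, so $\mathcal U_k$ is open.
The set $\bigcap_k\mathcal U_k$ has the required properties.
\end{proof}

\section{Generic asymptotics}\label{sec:asymp}

In this section $K=\overline U$ and $U$ is a smooth domain, so that \eqref{good}
holds on $U$ itself. To compare $g\in\cW$ with metrics that differ from it up to
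$\partial U$, we must bound the number of singular values of $T_g$ that are not
small. We do so using generic metrics on larger domains.

\begin{proposition}\label{prop:sum}
Let $g\in\cW$ and $\delta>0$. As $z\to\infty$ in $\Re z\ge\delta|z|$ outside a
negligible set,
\[
\sum_j\log\bigl(1+|z|^2\mu_j(T_g(z);U)\bigr)=O(|z|^{m-1/2}).
\]
\end{proposition}

\begin{proof}
Choose smooth domains $U=U_0\Subset U_1\Subset\dots\Subset U_\ell$, where
$\ell=2(m+1)(m+3)$. Put $h_0=g$, and use Theorem \ref{thm:ae} to choose
$h_i\in\cW(g_0,\overline{U_i})$ for $i\ge1$. Let $\Pi_i$ be the sum in the
statement, formed with $h_i$ and $U_i$. All estimates below hold for large $z$
in the sector outside a negligible set. By Lemmas \ref{lem:apriori} and
\ref{lem:width},
\begin{equation}\label{crude}
\Pi_\ell=O(|z|^{(m+1)(m+3)}).
\end{equation}

Fix $i<\ell$ and let $t_j=\mu_j(T_{h_i}(z);U_{i+1})$. Apply Lemma
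\ref{lem:local} on $U_{i+1}$ to the pair $(g',g)=(h_i,h_{i+1})$, and put
$L=QT_{h_{i+1}}(z)$. For trace class $L$ with $I+L$ invertible,
\[
\bigl\|{\textstyle\bigwedge^k}(I+L)^{-1}\bigr\|
\le\frac{\prod_j(1+\mu_j(L))}{|\det(I+L)|}.
\]
Indeed, in finite dimensions the left side times $|\det(I+L)|$ is the product of
all but the $k$ smallest singular values of $I+L$, and the general case follows
by approximation. The numerator is at most $e^{\Pi_{i+1}}$. The denominator is
$|\sigma_{h_i,h_{i+1}}(z)|$, which is at least $\exp(-|z|^{m+1/4})$ by
\eqref{factor} and the minimum modulus estimate for Hadamard products. By
\eqref{phys} and \eqref{good} for $h_{i+1}$, the other three factors in
\eqref{TT} have norms at most $e^{o(\gamma)}$. Hence, for every $k$,
\begin{equation}\label{prod}
\sum_{j\le k}\log t_j\le k\gamma+\Pi_{i+1}+|z|^{m+1/4}.
\end{equation}

By Lemma \ref{lem:decay}, restriction of solutions from $U_{i+1}$ to $U_i$ has
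trace norm at most $e^{-2c|z|}$, for some $c>0$. Let $k$ be the number of $t_j$
exceeding $e^{c|z|}$. Then \eqref{prod} gives
\[
k\le C|z|^{-1}(\Pi_{i+1}+|z|^{m+1/4}).
\]
On $U_i$, the operator $T_{h_i}(z)$ is the sum of an operator of rank at most
$k$ and one of trace norm at most $e^{-c|z|}$. Its norm is at most
$e^{o(\gamma)}$, by \eqref{good} for $h_i$. Therefore
\[
\Pi_i\le k\gamma+1\le|z|^{-3/4}\,\Pi_{i+1}+|z|^{m-1/2}.
\]
Iterating from \eqref{crude} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
Let $g\in\cW$ and $g'\in\cG(g_0,K)$. Apply \eqref{det} on $U$. Since
$\|Q\|=O(|z|)$, Weyl's inequality bounds $\log|\sigma_{g',g}(z)|$ by the sum in
Proposition \ref{prop:sum}. Lemma \ref{lem:count} then gives
\begin{equation}\label{compare}
\widetilde N_{g'}(r)-2\kappa\Vol(K,g')r^m
\le\widetilde N_g(r)-2\kappa\Vol(K,g)r^m+o(r^m).
\end{equation}
If $g'\in\cW$ as well, we may interchange the two metrics. This gives equality
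in \eqref{compare}, and also \eqref{relweyl}. Now fix one $g\in\cW$ and let
$N_{\rm ext}(r)$ be the positive part of
$\widetilde N_g(r)-2\kappa\Vol(K,g)r^m$. It is $O(r^m)$ by \eqref{upper}, and
the negative part is $o(r^m)$ by \eqref{weyl}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ball}]
Let $P$ be the hyperbolic Dirichlet Laplacian outside a ball $K_1$ concentric
with $K$, of radius $r_1<r_0$. By \cite[Theorem 1.2]{B10},
\begin{equation}\label{obstacle}
N_P(r)=\bigl(B^{(0)}-2\kappa\Vol(K_1,g_0)+B^{(2)}(r_1)+o(1)\bigr)r^m .
\end{equation}
Choose a smooth function $\chi$ that vanishes near $K_1$ and equals $1$ near
$X\setminus U$. The operators $W_1=P\chi-\chi\Delta_g$ and
$W_2=\chi P-\Delta_g\chi$ have coefficients supported in $K\setminus K_1$, and
\[
\chi R_g=R_P\chi+R_PW_1R_g,\qquad\chi R_P=R_g\chi-R_gW_2R_P .
\]
Consequently
\[
\chi R_P\chi=\chi^2R_g-R_gQR_g,\qquad Q=\chi W_1-W_2R_P(z)W_1 .
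\]
Since $\chi=1$ near infinity, the proof of \eqref{det} gives
$\sigma_{P,g}=\det(I+QT_g)$ on $L^2(U)$. Again $\|Q\|=O(|z|)$ for $\Re z\ge n$.
Proposition \ref{prop:sum} and Lemma \ref{lem:count} now yield
\[
\widetilde N_P(r)-\widetilde N_g(r)
\le2\kappa\bigl(V(g_0,g)-\Vol(K_1,g_0)\bigr)r^m+o(r^m).
\]
With \eqref{obstacle}, this says that
\[
\liminf_{r\to\infty}r^{-m}\widetilde N_g(r)
\ge B^{(0)}+2\kappa V(g,g_0)+B^{(2)}(r_1).
\]
Let $r_1\uparrow r_0$ and apply Fatou's lemma to \eqref{B2}. Together with
\eqref{ballupper}, this proves $\widetilde N_g(r)\sim B_gr^m$. As $N_g$ is
nondecreasing, it has the same asymptotics.
\end{proof}

\appendix

\section{Estimates for solutions}\label{app}

Here $\Omega\Subset\Omega'$ are smooth domains, $|z|$ is large, and a
\emph{solution} is a function satisfying \eqref{eq} in $\Omega'$. All constants
are uniform for $g$ in a compact subset of $\cG(g_0,K)$.

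\begin{lemma}\label{lem:decay}
For $\Re z\ge n$, restriction from the space of solutions in $L^2(\Omega')$ to
$H^2(\Omega)$ has trace norm at most $|z|^Ce^{-c\Re z}$.
\end{lemma}

\begin{proof}
Take $\chi\in C_0^\infty(\Omega')$ equal to $1$ near $\overline\Omega$. For a
solution $u$ we have $\chi u=R_g(z)[\Delta_g,\chi]u$, and
$\|[\Delta_g,\chi]u\|\le C|z|\,\|u\|_{L^2(\Omega')}$. In the formula
\[
R_g(z)=\int_0^\infty e^{-tz}\,
\frac{\sin t\sqrt{\Delta_g-n^2/4}}{\sqrt{\Delta_g-n^2/4}}\,dt,
\]
the integrand has norm at most $te^{-t\Re z/2}$. By finite propagation speed,
only $t\ge2c$ contributes to $u$ on a fixed neighborhood of $\overline\Omega$.
Interior estimates then give
\[
\|u\|_{H^{m+3}(\Omega)}\le|z|^Ce^{-c\Re z}\|u\|_{L^2(\Omega')}.
\]
The inclusion $H^{m+3}(\Omega)\subset H^2(\Omega)$ is of trace class.
\end{proof}

The next proof iterates the Poincar\'e and Caccioppoli inequalities, a device
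familiar from \cite{CM,BH}.

\begin{lemma}\label{lem:width}
If $\Lambda\ge|z|$ and $\sup_{\Omega'\times\Omega'}|T_g(z)|\le e^\Lambda$, then
\[
\sum_j\log\bigl(1+e^\Lambda\mu_j(T_g(z);\Omega)\bigr)\le C\Lambda^{m+1}.
\]
\end{lemma}

\begin{proof}
Let $\Omega_t$ be the $t$-neighborhood of $\Omega$, and fix $d>0$ with
$\Omega_{3d}\subset\Omega'$. Let $k\ge\Lambda$ be an integer and $0<\eta<d/4$.
Cover $\Omega_{2d}$ by at most $C_\eta k^m$ balls of radius $\eta/k$, with
bounded overlap. Suppose that a solution $u$ has mean zero on each ball. For
$t\le2d$, the Poincar\'e and Caccioppoli inequalities give
\[
\|u\|_{L^2(\Omega_t)}\le\frac{C\eta}k\|du\|_{L^2(\Omega_{t+2\eta/k})}
\le C'\eta\,\|u\|_{L^2(\Omega_{t+d/k})},
\]
with $C'$ independent of $\eta$ and $k$. Fix $\eta$ so that $C'\eta\le1/e$, and
iterate $k$ times from $t=d$. An interior estimate gives
$\|u\|_{H^2(\Omega)}\le Ck^2e^{-k}\|u\|_{L^2(\Omega')}$. By the min-max
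principle,
\[
\mu_j(T_g(z);\Omega)\le Ck^2e^{\Lambda-k}\quad\text{for }j>Ck^m .
\]
Also $\mu_1\le C\Lambda^2e^\Lambda$. So the first $O(\Lambda^m)$ terms of the
sum are each $O(\Lambda)$, and the rest contribute at most
$C\sum_{k\ge3\Lambda}k^{m+2}e^{2\Lambda-k}=O(1)$.
\end{proof}

The last estimate is an inequality of Markov type. Its point is that the same
domain appears on both sides.

\begin{lemma}\label{lem:markov}
If $\Lambda\ge|z|$ and $\sup_{\Omega'\times\Omega'}|T_g(z)|\le e^\Lambda$, then
for each $k$,
\[
\|T_g(z)\|_{C^k(\overline\Omega\times\overline\Omega)}
\le\Lambda^{C_k}M,\qquad M=\max\Bigl(1,\sup_{\Omega\times\Omega}|T_g(z)|\Bigr).
\]
\end{lemma}

\begin{proof}
We first show that a solution with $|u|\le1$ on $\Omega$ and $|u|\le e^\Lambda$
on $\Omega'$ satisfies $\|u\|_{C^k(\overline\Omega)}\le\Lambda^{C_k}$. Put
$\rho=1/\Lambda$. Any $x\in\overline\Omega$ lies in the closure of a geodesic
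ball $B(p,\rho)\subset\Omega$. Let $v$ be the real or imaginary part of
$u\,\exp(\tau\sqrt{n^2/4-z^2})$. It is harmonic on
$\Omega'\times\mathbb R_\tau$, and we may assume that it does not vanish
identically near $(p,0)$. With $B_t$ the ball of radius $t$ about $(p,0)$, set
\[
h(t)=t^{-m}\int_{\partial B_t}v^2,\qquad
\nu(t)=\frac{t\int_{B_t}|dv|^2}{\int_{\partial B_t}v^2}.
\]
The monotonicity theorem of Garofalo and Lin \cite{GL} states that
$e^{Ct}\nu(t)$ is nondecreasing for small $t$. Moreover,
$(\log h)'=2\nu/t+O(1)$. The constants depend only on the metric. Hence, for
$0\le d\le\Lambda^{-2}$,
\[
\log\frac{h(\rho+d)}{h(\rho)}\le\frac C\Lambda\,\nu(2\rho)+C,\qquad
\nu(2\rho)\le C\log\frac{h(3\rho)}{h(\rho)}+C .
\]
It follows that $h(\rho+d)\le Ch(\rho)^{1-\theta}h(3\rho)^\theta$ with
$\theta=C/\Lambda<1$. Now $h(t)\le C$ for $t\le\rho$, and
$h(3\rho)\le Ce^{2\Lambda}$. So $h$ is bounded on $(0,\rho+\Lambda^{-2}]$. In
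particular, $v$ is bounded in $L^2$ on the ball of radius $\Lambda^{-2}$ about
$(x,0)$. Interior estimates on this ball prove the claim.

Apply the claim to $T_g(z;\cdot,y)/M$ for $y\in\Omega$. For
$x\in\overline\Omega$, it shows that the solution
$\partial_x^\alpha T_g(z;x,\cdot)$ is bounded by $\Lambda^CM$ on $\Omega$. By
interior estimates in $x$, this solution is bounded by $\Lambda^Ce^\Lambda$ on
$\Omega'$. A second application of the claim bounds its derivatives in $y$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} M. Bebendorf and W. Hackbusch, \emph{Existence of
$\mathcal H$-matrix approximants to the inverse FE-matrix of elliptic operators
with $L^\infty$-coefficients}, Numer. Math. \textbf{95} (2003).

\bibitem{BMS} W. Bordeaux Montrieux and J. Sj\"ostrand, \emph{Almost sure Weyl
asymptotics for non-self-adjoint elliptic operators on compact manifolds},
Ann. Fac. Sci. Toulouse Math. \textbf{19} (2010); arXiv:0903.2937.

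\bibitem{B08} D. Borthwick, \emph{Upper and lower bounds on resonances for
manifolds hyperbolic near infinity}, Comm. Partial Differential Equations
\textbf{33} (2008), 1507--1539; arXiv:0710.3894.

\bibitem{B10} D. Borthwick, \emph{Sharp upper bounds on resonances for
perturbations of hyperbolic space}, Asymptot. Anal. \textbf{69} (2010);
arXiv:0910.2439.

\bibitem{BCHP} D. Borthwick, T. J. Christiansen, P. D. Hislop and P. A. Perry,
\emph{Resonances for manifolds hyperbolic near infinity: optimal lower bounds on
order of growth}, Int. Math. Res. Not. (2011); arXiv:1005.5400.

\bibitem{BC} D. Borthwick and C. Crompton, \emph{Resonance asymptotics for
Schr\"odinger operators on hyperbolic space}, J. Spectr. Theory \textbf{4}
(2014); arXiv:1303.6660.

\bibitem{CH} T. Christiansen and P. D. Hislop, \emph{The resonance counting
function for Schr\"odinger operators with generic potentials}, Math. Res. Lett.
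\textbf{12} (2005).

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Harmonic functions on
manifolds}, Ann. of Math. \textbf{146} (1997).

\bibitem{CV} C. Cuevas and G. Vodev, \emph{Sharp bounds on the number of
resonances for conformally compact manifolds with constant negative curvature
near infinity}, Comm. Partial Differential Equations \textbf{28} (2003).

\bibitem{Cun} T. Cunningham, \emph{Schr\"odinger operators with generic
potentials achieve maximal resonance density}, arXiv:2606.09358.

\bibitem{DV} T.-C. Dinh and D.-V. Vu, \emph{Asymptotic number of scattering
resonances for generic Schr\"odinger operators}, Comm. Math. Phys. \textbf{326}
(2014); arXiv:1207.4273.

\bibitem{GL} N. Garofalo and F.-H. Lin, \emph{Monotonicity properties of
variational integrals, $A_p$ weights and unique continuation}, Indiana Univ.
Math. J. \textbf{35} (1986).

\bibitem{Gui} C. Guillarmou, \emph{Resonances and scattering poles on
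asymptotically hyperbolic manifolds}, Math. Res. Lett. \textbf{12} (2005);
arXiv:math/0403545.

\bibitem{GN} C. Guillarmou and F. Naud, \emph{Wave $0$-trace and length spectrum
on convex co-compact hyperbolic manifolds}, Comm. Anal. Geom. \textbf{14}
(2006).

\bibitem{GZ95} L. Guillop\'e and M. Zworski, \emph{Polynomial bounds on the
number of resonances for some complete spaces of constant negative curvature
near infinity}, Asymptotic Anal. \textbf{11} (1995).

\bibitem{GZ97} L. Guillop\'e and M. Zworski, \emph{Scattering asymptotics for
Riemann surfaces}, Ann. of Math. \textbf{145} (1997).

\bibitem{HS} M. Hager and J. Sj\"ostrand, \emph{Eigenvalue asymptotics for
randomly perturbed non-selfadjoint operators}, Math. Ann. \textbf{342} (2008).

\bibitem{HSY} B. R. Hunt, T. Sauer and J. A. Yorke, \emph{Prevalence: a
translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull.
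Amer. Math. Soc. \textbf{27} (1992).

\bibitem{MM} R. Mazzeo and R. B. Melrose, \emph{Meromorphic extension of the
resolvent on complete spaces with asymptotically constant negative curvature},
J. Funct. Anal. \textbf{75} (1987).

\bibitem{Sj09} J. Sj\"ostrand, \emph{Eigenvalue distribution for
non-self-adjoint operators with small multiplicative random perturbations},
Ann. Fac. Sci. Toulouse Math. \textbf{18} (2009).

\bibitem{Sj14} J. Sj\"ostrand, \emph{Weyl law for semi-classical resonances with
randomly perturbed potentials}, M\'em. Soc. Math. Fr. \textbf{136} (2014);
arXiv:1111.3549.

\end{thebibliography}
\end{document}
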